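\documentclass[11pt,leqno]{amsart}

\usepackage{amsmath,amssymb,a4wide}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\def\C{{\mathbb C}}
\def\R{{\mathbb R}}
\def\Sp{{\mathbb S}}
\def\CB{\mathcal{B}}
\def\CD{\mathcal{D}}
\def\CE{\mathcal{E}}
\def\CN{\mathcal{N}}
\def\CO{\mathcal{O}}
\def\CQ{\mathcal{Q}}
\def\CR{\mathcal{R}}
\def\CU{\mathcal{U}}
\def\CV{\mathcal{V}}
\def\eps{\varepsilon}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\res}{\operatorname{Res}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dive}{\operatorname{div}}

\title{Failure of the Weyl law for resonances}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In every dimension $n \geq 2$, we construct real smooth compactly supported potentials for which the number of resonances of modulus at most $r$, divided by $r^{n}$, has no limit as $r \to + \infty$.
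\end{abstract}

\maketitle

\section{Introduction} \label{s1}

This note concerns the Schr\"odinger operators
\begin{equation}
P_{V} = - \Delta + V ( x )
\end{equation}
on $L^{2} ( \R^{n} )$, with $V \in C_{0}^{\infty} ( \R^{n} ; \R )$. The cut-off resolvent $\chi ( P_{V} - \lambda^{2} )^{- 1} \chi$ continues meromorphically from $\im \lambda > 0$ to $\im \lambda < 0$ through $] 0 , + \infty [$. Its poles in the lower half-plane, repeated according to their multiplicity, form the set of resonances $\res ( V )$. The book of Dyatlov and Zworski \cite{DyZw} contains the background. We study the counting function
\begin{equation}
N_{V} ( r ) = \# \{ \lambda \in \res ( V ) ; \ 1 \leq \vert \lambda \vert \leq r \} .
\end{equation}
For odd $n$, this is the usual counting function up to a bounded term. For even $n$, it counts the resonances on the sheet $- \pi < \arg \lambda < 0$.

In dimension one, every potential obeys a Weyl law: $N_{V} ( r ) / r$ tends to $2 / \pi$ times the diameter of $\supp V$ (Zworski \cite{Zw87}, see also Froese \cite{Fr}). In higher dimension, one has $N_{V} ( r ) = \CO ( r^{n} )$ (Zworski \cite{Zw89b}, Vodev \cite{Vo1,Vo2}). Whether $N_{V} ( r ) / r^{n}$ always converges is a basic question of the subject, which to our knowledge has remained open (see the introductions of Stefanov \cite{St} and of Dinh and Vu \cite{DiVu}). We answer it in the negative.

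Our potentials are supported in a small ball carrying two thin fins. For $\eps > 0$ small, let
\begin{equation}
K_{\eps} = \{ \vert x \vert \leq \eps \} \cup \big\{ \vert x \vert \leq 1 ; \ \min ( \vert x_{1} \vert , \vert x_{2} \vert ) \leq \eps \vert x \vert \big\} ,
\end{equation}
and let $\CV_{\eps}$ be the Fr\'echet space of the $V \in C^{\infty} ( \R^{n} ; \R )$ supported in $K_{\eps}$. We also write $N_{V} ( r , \theta )$ for the number of resonances in the box $[ r , 2 r ] + i [ - \theta r , 0 [$.

\begin{theorem}[Failure of the Weyl law]\sl \label{t1}
Let $n \geq 2$. There are constants $c , C > 0$, depending only on $n$, with the following property. For all $\eps > 0$ small enough, there exist $\gamma , \theta_{0} > 0$ and a dense $G_{\delta}$ subset of $\CV_{\eps}$ whose elements $V$ satisfy the two assertions below.

$i)$ The function $N_{V} ( r ) / r^{n}$ has no limit. More precisely,
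\begin{equation}
\limsup_{r \to + \infty} \frac{N_{V} ( r )}{r^{n}} \geq \liminf_{r \to + \infty} \frac{N_{V} ( r )}{r^{n}} + \gamma .
\end{equation}

$ii)$ For all $0 < \theta \leq \theta_{0}$,
\begin{equation}
\liminf_{r \to + \infty} \frac{N_{V} ( r , \theta )}{r^{n}} \leq C \eps \qquad \text{and} \qquad \limsup_{r \to + \infty} \frac{N_{V} ( r , \theta )}{r^{n}} \geq c .
\end{equation}
The same holds with $\CV_{\eps}$ replaced by $\{ V \in \CV_{\eps} ; \ V \geq 0 \}$.
\end{theorem}

By $ii)$, the density of resonances near the real axis can oscillate by a factor as large as we wish. Moreover, the scaling $V \mapsto R^{2} V ( R x )$ multiplies the resonances by $R$ and, for $R$ large, sends any given potential into $\CV_{\eps}$. Hence the potentials without Weyl law are dense in $C_{0}^{\infty} ( \R^{n} ; \R )$.

Earlier results went in the positive direction. In odd dimension, Zworski \cite{Zw89a} obtained a Weyl law for radial potentials with a jump at the boundary of a ball. Stefanov \cite{St} identified the constant and showed that it is maximal among the potentials supported in this ball. Christiansen and Hislop \cite{ChHi05,ChHi10} proved that the counting function has order of growth $n$ for generic bounded potentials. Building on Christiansen \cite{Ch12}, Dinh and Vu \cite{DiVu} proved the Weyl law outside a pluripolar set of parameters, for holomorphic families supported in a ball and containing one of Zworski's potentials. Further generic results are due to Dinh and Nguy\^en \cite{DiNg} and to Cunningham \cite{Cu}, and Sj\"ostrand \cite{Sj} treated random perturbations in the semiclassical regime. Some operators are known to have fewer resonances than expected: complex potentials (Christiansen \cite{Ch06}), quantum graphs (Davies and Pushnitski \cite{DaPu}) and point interactions (Lipovsk\'y and Lotoreichik \cite{LiLo}). In these examples the limit still exists, and only its value is unusual.

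The idea of the proof comes from the resonance instability found by Bony, Fujii\'e, Ramond and Zerzeri \cite{BFRZ}. In their example, the matrix describing the return of the waves is nilpotent, so that the expected resonances are absent. This matrix comes with a factor which grows exponentially with the distance to the real axis. A very small real perturbation which destroys the nilpotency is therefore enough to bring the resonances back.

We use this mechanism with about $r^{n - 1}$ channels instead of three, which makes it visible at the scale $r^{n}$. The informal picture is as follows. A wave running along a chord of length $L$ from one fin to the other is amplified by $e^{L \vert \im \lambda \vert}$. If $V$ is analytic in the radial variable, such a wave cannot come back, since $x \cdot \xi$ increases along the rays and is conserved by the reflections on a cone. An exponentially small real perturbation, tuned to one frequency scale $r$, restores the way back and creates $c r^{n}$ resonances. Radially analytic potentials being dense, the two regimes can alternate forever.

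Several tools are borrowed as well. The contrast between analytic operators, whose determinants can be reduced by complex deformation, and their small perturbations appears in Melin and Sj\"ostrand \cite{MeSj} and Hager and Sj\"ostrand \cite{HaSj}. The deformation used here is that of Hunziker \cite{Hu}. Subharmonicity with respect to the potential was brought to resonance counting by Christiansen \cite{Ch05}.

Theorem \ref{t1} does not decide whether the lower limit of $N_{V} ( r ) / r^{n}$ is positive for every real $V \neq 0$ (see Zworski \cite{Zw17} for this problem). Our argument also says nothing about obstacles or metrics, since it uses that $V$ is a lower order term.

Section \ref{s2} describes the radially analytic potentials and their perturbations. Section \ref{s3} estimates their scattering determinants and deduces Theorem \ref{t1}.

\section{Construction of the potentials} \label{s2}

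We write $\Sp$ for the unit sphere of $\R^{n}$ and $\Vert V \Vert$ for the supremum norm of a potential. The positive constants $c , C , c_{j} , C_{j}$ depend only on $n$. In contrast, the symbols $\CO$, $o$ and the words ``$r$ large'' may depend on all the quantities fixed before $r$, such as $\eps$, $\theta$ and $V$.

We call $V \in \CV_{\eps}$ {\sl radially analytic} if there is a continuous function $v$ on $\C \times \Sp$, entire in the first variable, such that
\begin{equation} \label{a1}
V ( \rho \omega ) = v ( \rho , \omega ) \qquad \text{for } 2 \eps \leq \rho \leq 1 - 2 \eps , \ \omega \in \Sp .
\end{equation}
These potentials are dense in $\CV_{\eps}$. To see this, take $\chi , \widetilde{\chi} \in C_{0}^{\infty} ( ] \eps , 1 [ ; [ 0 , 1 ] )$ with $\chi = 1$ on $[ 2 \eps , 1 - 2 \eps ]$ and $\widetilde{\chi} = 1$ on $\supp \chi$. For $V \in \CV_{\eps}$, the functions
\begin{equation} \label{a2}
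( 1 - \chi ( \rho ) ) V ( \rho \omega ) + \chi ( \rho ) \sqrt{\frac{k}{\pi}} \int_{\R} e^{- k ( \rho - s )^{2}} \widetilde{\chi} ( s ) V ( s \omega ) \, d s
\end{equation}
belong to $\CV_{\eps}$, because $K_{\eps}$ is conic in $\eps < \vert x \vert < 1$. They are radially analytic, tend to $V$ as $k \to + \infty$, and are non-negative if $V$ is.

The perturbation will imitate a cloud of point scatterers placed on the two fins. Let $x^{0} = ( 0 , 1 / 2 , 0 , \ldots )$, $y^{0} = ( 1 / 2 , 0 , 0 , \ldots )$, $L = \vert x^{0} - y^{0} \vert = 1 / \sqrt{2}$ and
\begin{equation*}
X = \{ x ; \ x_{1} = 0 , \ \vert x - x^{0} \vert \leq a \} , \qquad Y = \{ y ; \ y_{2} = 0 , \ \vert y - y^{0} \vert \leq a \} .
\end{equation*}
The mixed Hessian of $\vert x - y \vert$ at $( x^{0} , y^{0} )$ is $( e , e' ) \mapsto - L^{- 1} \Pi e \cdot \Pi e'$, where $\Pi$ is the orthogonal projection onto $( x^{0} - y^{0} )^{\perp}$. It is non-degenerate on $T X \times T Y$, since $x^{0} - y^{0}$ is transversal to both discs. We can thus fix $0 < a \leq L / 1000$, depending only on $n$, so that the functions
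\begin{equation} \label{a3}
Y \ni y \longmapsto \frac{\vert x - y \vert - \vert x' - y \vert}{\vert x - x' \vert} , \qquad x \neq x' \in X ,
\end{equation}
have gradients bounded away from $0$. They also form a bounded set in $C^{\infty} ( Y )$. From now on, $\eps \leq a$.

The points $p_{j}$ of the cloud interact through the matrix $\CQ$ with entries
\begin{equation} \label{a4}
\CQ_{i , j} = g_{\lambda} ( p_{i} - p_{j} ) , \qquad g_{\lambda} ( x ) = \int_{\Sp} e^{i \lambda x \cdot \omega} d \omega .
\end{equation}
We choose them so that all the singular values of $\CQ$ are exponentially large.

\begin{lemma}\sl \label{l1}
Let $0 < \theta \leq 1 / 4$. For $r$ large, there exist $\lambda \in \C$ and $p_{1} , \ldots , p_{2 m} \in X \cup Y$ such that
\begin{equation*}
\vert \lambda - r \vert = \theta r , \qquad \tau : = \im \lambda \geq \theta r / 2 , \qquad c r^{n - 1} \leq m \leq C r^{n - 1} , \qquad \Vert \CQ^{- 1} \Vert \leq e^{- ( L - 31 a ) \tau} .
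\end{equation*}
\end{lemma}

\begin{proof}
With $\sigma = \lambda \vert x \vert$, we have $g_{\lambda} ( x ) = ( 2 \pi )^{n / 2} \sigma^{1 - n / 2} J_{n / 2 - 1} ( \sigma )$. The asymptotics of the Hankel functions give
\begin{equation} \label{a5}
g_{\lambda} ( x ) = \sigma^{\frac{1 - n}{2}} \big( e^{i \sigma} b_{+} ( \sigma ) + e^{- i \sigma} b_{-} ( \sigma ) \big) ,
\end{equation}
where $b_{\pm}$ are holomorphic and bounded in $\re \sigma > 1$, and $\vert b_{\pm} \vert \to ( 2 \pi )^{( n - 1 ) / 2}$ at infinity. For $( x , y ) \in X \times Y$ and $\vert \lambda - r \vert \leq \theta r$, set
\begin{equation*}
k_{\lambda} ( x , y ) = \vert x - y \vert^{\frac{1 - n}{2}} b_{-} ( \lambda \vert x - y \vert ) e^{- i \lambda ( \vert x - y \vert - L )} .
\end{equation*}
Then $\vert k_{\lambda} \vert \leq C e^{2 a \theta r}$ and, for $r$ large, $\vert k_{r} \vert \geq 1$.

We first work at $\lambda = r$. Take $\psi \geq 0$, smooth and supported in the interior of $Y$, with $\int_{Y} \psi = 1$. Let $x^{1} , \ldots , x^{N}$ be a maximal $M / r$-separated subset of $X$, and consider the Gram matrix
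\begin{equation*}
\Gamma_{i , j} = \int_{Y} k_{r} ( x^{i} , y ) \overline{k_{r} ( x^{j} , y )} \psi ( y ) \, d y .
\end{equation*}
Its diagonal entries are at least $1$. By the Cauchy inequalities, $b_{-} ( r \vert x - y \vert )$ is bounded in $C^{\infty}$. Integrating by parts with the phase \eqref{a3}, we get $\vert \Gamma_{i , j} \vert \leq C ( r \vert x^{i} - x^{j} \vert )^{- n}$ for $i \neq j$. As $X$ has dimension $n - 1$, it follows that $\sum_{j \neq i} \vert \Gamma_{i , j} \vert \leq C M^{- n} \leq 1 / 2$ for a suitable $M$ depending only on $n$. Hence $\det \Gamma \geq 2^{- N}$ and $c r^{n - 1} \leq N \leq C r^{n - 1}$. The Gram identity
\begin{equation*}
N ! \det \Gamma = \int_{Y^{N}} \big\vert \det \big( k_{r} ( x^{i} , y^{j} ) \big) \big\vert^{2} \prod_{j} \psi ( y^{j} ) \, d y^{j}
\end{equation*}
then provides $y^{1} , \ldots , y^{N} \in Y$ such that $D ( \lambda ) = \det ( k_{\lambda} ( x^{i} , y^{j} ) )$ satisfies $\vert D ( r ) \vert \geq 1$.

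We now move to complex $\lambda$. For $r$ large and $\vert \lambda - r \vert \leq \theta r$, each minor of order $\ell$ of $( k_{\lambda} ( x^{i} , y^{j} ) )$ is bounded by $( C N e^{2 a \theta r} )^{\ell} \leq e^{3 a \theta r \ell}$. The mean of $\ln \vert D \vert$ on the circle $\vert \lambda - r \vert = \theta r$ is non-negative, and the arc $\im \lambda \geq \theta r / 2$ is one third of this circle. We can therefore fix $\lambda$ on this arc with $\vert D ( \lambda ) \vert \geq e^{- 6 a \theta r N}$.

Next, we extract a submatrix by the maximal volume argument (see \cite{GoTy}). Let $d_{\ell}$ be the largest modulus of a minor of order $\ell$, with $d_{0} = 1$, and let $m \in \{ 0 , \ldots , N \}$ maximize $d_{\ell} e^{15 a \theta r \ell}$. Comparison with $\ell = N$ gives $e^{18 a \theta r m} \geq e^{9 a \theta r N}$, so that $m \geq N / 2$. Comparison with $\ell = m - 1$ gives $d_{m - 1} / d_{m} \leq e^{15 a \theta r} \leq e^{30 a \tau}$. By Cramer's rule, a submatrix $H$ realizing $d_{m}$ satisfies $\Vert H^{- 1} \Vert \leq m e^{30 a \tau}$.

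Let $p_{1} , \ldots , p_{2 m}$ be the points $x^{i}$ and $y^{j}$ which index the rows and the columns of $H$. We use \eqref{a5} for the off-diagonal blocks of $\CQ$ and $\vert g_{\lambda} ( x ) \vert \leq C e^{\tau \vert x \vert}$ for the diagonal ones. This yields
\begin{equation*}
\CQ = \lambda^{\frac{1 - n}{2}} e^{- i \lambda L} \begin{pmatrix} 0 & H \\ {}^{t} H & 0 \end{pmatrix} + \CO ( m e^{2 a \tau} ) .
\end{equation*}
The first term has an inverse of norm at most $r^{C} e^{- ( L - 30 a ) \tau}$. Since $32 a < L$, a Neumann series concludes the proof.
\end{proof}

It remains to replace the point masses by smooth functions. Let $\chi_{0} \in C_{0}^{\infty} ( ] - \frac{\eps}{4 n} , \frac{\eps}{4 n} [ ; [ 0 , 1 ] )$ be equal to $1$ near $0$, and set
\begin{equation*}
w ( x ) = \prod_{j = 1}^{n} \chi_{0} ( x_{j} ) e^{- \kappa r x_{j}^{2} / 2} \frac{\sin ( \kappa r x_{j} )}{\pi x_{j}} .
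\end{equation*}
Without $\chi_{0}$, the Fourier transform of one factor would be
\begin{equation*}
\frac{1}{\sqrt{2 \pi \kappa r}} \int_{- \kappa r}^{\kappa r} e^{- ( \zeta - \xi )^{2} / ( 2 \kappa r )} d \xi .
\end{equation*}
For $\kappa > 8$ and complex $\vert \zeta \vert \leq 4 r$, this differs from $1$ by at most $2 e^{- ( \kappa - 8 ) r / 2}$. Inserting $\chi_{0}$ changes it by at most $\int ( 1 - \chi_{0} ( s ) ) e^{4 r \vert s \vert - \kappa r s^{2} / 2} \vert s \vert^{- 1} d s$. We fix $\kappa$, depending on $\eps$, so large that both errors are $\CO ( e^{- 2 r} )$. Then, for $r$ large,
\begin{equation} \label{a6}
\vert \widehat{w} ( \zeta ) - 1 \vert \leq e^{- r} \qquad \text{for } \zeta \in \C^{n} , \ \vert \zeta \vert \leq 4 r .
\end{equation}

With the data of Lemma \ref{l1}, the perturbation is the real potential
\begin{equation} \label{a7}
W_{r , \theta} ( x ) = e^{- 3 L \tau / 4} \sum_{j = 1}^{2 m} w ( x - p_{j} ) .
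\end{equation}
It is supported in the closed $\eps / 4$-neighborhood $K'$ of $X \cup Y$, which lies in the interior of $K_{\eps}$. Each derivative of $w$ is polynomially bounded in $r$. Thus, for $\theta$ fixed,
\begin{equation} \label{a8}
W_{r , \theta} \longrightarrow 0 \quad \text{in } \CV_{\eps} \text{ as } r \to + \infty .
\end{equation}

\section{Proof of the oscillation} \label{s3}

We count the resonances by means of the scattering determinant. Let $B$ be the unit ball, and view $R_{0} ( \lambda ) = ( - \Delta - \lambda^{2} )^{- 1}$, $\im \lambda > 0$, as an operator on $L^{2} ( B )$. It extends holomorphically across $\R \setminus \{ 0 \}$ and satisfies $\Vert R_{0} ( \lambda ) \Vert \leq C_{0} / \vert \lambda \vert$ for $\im \lambda \geq 0$, $\vert \lambda \vert \geq 1$ (see \cite{Ag,DyZw}). For $V \in L^{\infty} ( B ; \C )$ and
\begin{equation} \label{b1}
\im \lambda \geq 0 , \qquad \vert \lambda \vert \geq r_{V} : = 1 + 8 C_{0} \Vert V \Vert ,
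\end{equation}
the operator $T_{V} = ( 1 + V R_{0} ( \lambda ) )^{- 1} V$ has norm at most $2 \Vert V \Vert$. Let $E_{\pm} : L^{2} ( \Sp ) \to L^{2} ( B )$ have kernel $e^{\pm i \lambda x \cdot \omega}$, and set
\begin{equation} \label{b2}
A_{V} ( \lambda ) = \nu ( \lambda ) \, {}^{t} E_{-} T_{V} E_{+} , \qquad \nu ( \lambda ) = \frac{\lambda^{n - 2}}{2 i ( 2 \pi )^{n - 1}} , \qquad s_{V} ( \lambda ) = \det ( 1 + A_{V} ( \lambda ) ) .
\end{equation}
The operator $1 + A_{V}$ is the scattering matrix, and $s_{V} ( \lambda )$ is holomorphic in $( V , \lambda )$. We use the following known fact. If $V$ is real and $\lambda$ satisfies \eqref{b1} with $\im \lambda > 0$, the order of vanishing of $s_{V}$ at $\lambda$ equals the multiplicity of $\overline{\lambda}$ in $\res ( V )$. See \cite[Chapter 3]{DyZw} for odd $n$ and \cite{ChHi16} for even $n$.

For $\lambda > 0$, Stone's formula reads $R_{0} ( \lambda ) - R_{0} ( - \lambda ) = - \nu E_{+} E_{+}^{*}$. Hence $\vert \nu \vert \Vert E_{\pm} \Vert^{2} \leq 2 C_{0} / \vert \lambda \vert$ and $\Vert A_{V} \Vert \leq 1 / 2$ for all real $\lambda$ in \eqref{b1}. For these $\lambda$, the Hilbert--Schmidt norms of $E_{\pm}$ are constant. Therefore $\ln s_{V} = \tr \ln ( 1 + A_{V} )$ is a continuous determination of the logarithm, and
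\begin{equation} \label{b3}
\vert \ln s_{V} ( \lambda ) \vert \leq C \Vert V \Vert \vert \lambda \vert^{n - 2} \qquad \text{for } \lambda \in \R , \ \vert \lambda \vert \geq r_{V} .
\end{equation}

For $r > 2 r_{V}$, we define on the half-annulus $\CD = \{ \im z > 0 , \ 1 / 2 < \vert z \vert < 3 \}$ the subharmonic function
\begin{equation}
u_{V , r} ( z ) = r^{- n} \ln \vert s_{V} ( r z ) \vert , \qquad \text{and we set} \qquad I ( V , r ) = \int_{\CD} u_{V , r} .
\end{equation}
Integrals over subsets of $\CD$ are taken with respect to the area. For $r$ fixed, the map $V \mapsto u_{V , r} \in L^{1} ( \CD )$ is continuous on the open set $\{ 2 r_{V} < r \}$. Indeed, $s_{V} ( r \, \cdot )$ is holomorphic near $\overline{\CD}$, depends continuously on $V$ and does not vanish identically by \eqref{b3}.

The first lemma is a version of the Jensen formulas of \cite{Ch12,St}.

\begin{lemma}\sl \label{l2}
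Let $V \in \CV_{\eps}$.

$i)$ With $c_{0} = \frac{2 \pi}{n} \int_{1 / 2}^{3} \rho^{n + 1} d \rho$, we have
\begin{equation*}
c_{0} \liminf_{r \to + \infty} \frac{N_{V} ( r )}{r^{n}} \leq \liminf_{r \to + \infty} I ( V , r ) \leq \limsup_{r \to + \infty} I ( V , r ) \leq c_{0} \limsup_{r \to + \infty} \frac{N_{V} ( r )}{r^{n}} .
\end{equation*}

$ii)$ For $\varphi \in C_{0}^{\infty} ( \{ 1 / 2 < \vert z \vert < 3 \} )$, we have
\begin{equation*}
r^{- n} \sum_{\lambda \in \res ( V )} \varphi ( \overline{\lambda} / r ) = \frac{1}{2 \pi} \int_{\CD} u_{V , r} \Delta \varphi + \CO ( r^{- 2} ) .
\end{equation*}
\end{lemma}

\begin{proof}
Apply the argument principle to $s_{V}$ in an upper half-annulus with fixed inner radius and outer radius $t$. By \eqref{b3} and the Cauchy--Riemann equations,
\begin{equation*}
2 \pi N_{V} ( t ) = t \frac{d}{d t} \int_{0}^{\pi} \ln \vert s_{V} ( t e^{i \theta} ) \vert \, d \theta + \CO ( t^{n - 2} ) ,
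\end{equation*}
for $t$ outside a discrete set. The integral is continuous in $t$. Dividing by $t$ and integrating, we find
\begin{equation*}
I ( V , r ) = 2 \pi r^{- n} \int_{1 / 2}^{3} \Big( \int_{1}^{r \rho} N_{V} ( t ) \frac{d t}{t} \Big) \rho \, d \rho + \CO ( r^{- 1} ) ,
\end{equation*}
which implies $i)$.

Assertion $ii)$ is Green's formula in $\CD$. With $z = x + i y$ and $u = u_{V , r}$, the boundary terms are the integrals over $\R$ of $u \partial_{y} \varphi$ and $\varphi \partial_{y} u$. Since $\partial_{y} u = - r^{- n} \partial_{x} \im \ln s_{V} ( r x )$ on $\R$, both are $\CO ( r^{- 2} )$ by \eqref{b3} and an integration by parts.
\end{proof}

We turn to upper bounds. The second one is the precise form of the absence of return described in the introduction.

\begin{lemma}\sl \label{l3}
$i)$ For all $V \in L^{\infty} ( B ; \C )$ and $r > 2 r_{V}$, we have $u_{V , r} \leq C_{1}$ in $\CD$.

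$ii)$ There is $\theta_{\eps} > 0$, depending only on $n$ and $\eps$, with the following property. Let $V \in \CV_{\eps}$ be radially analytic and $0 < \theta_{1} < \theta_{\eps}$. Then, for $r$ large,
\begin{equation*}
u_{t V , r} ( z ) \leq C_{2} \eps \im z ,
\end{equation*}
for all $t \in [ 1 , 2 ]$ and all $z \in \CD$ with $\re z > 0$ and $\theta_{1} \leq \im z \leq \theta_{\eps}$.
\end{lemma}

\begin{proof}
For $A$ of trace class, let $\Lambda ( A ) = \ln \det ( 1 + \vert A \vert )$. Weyl's inequality gives $\ln \vert \det ( 1 + A ) \vert \leq \Lambda ( A )$, and $\Lambda ( A + A' ) \leq \Lambda ( A ) + \Lambda ( A' )$ by \cite{SeSi}. In particular, if $A$ is at distance at most $\delta$ in trace norm from an operator of rank $k$,
\begin{equation} \label{b4}
\Lambda ( A ) \leq k \ln ( 1 + \delta + \Vert A \Vert ) + \delta .
\end{equation}

We combine this with the following remark. Let $G \subset B$, $x^{*} \in B$ and $\zeta : G \to \C^{n}$ with $\vert \zeta - x^{*} \vert \leq R$. Consider the operator from $L^{2} ( \Sp )$ to $L^{2} ( G )$ with kernel $e^{\pm i \lambda \zeta ( x ) \cdot \omega}$. For every integer $\ell \geq 8 R \vert \lambda \vert$,
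\begin{equation} \label{b5}
\text{it is within } C e^{\im \lambda - \ell} \text{ of an operator of rank at most } 2 \ell^{n - 1} ,
\end{equation}
in Hilbert--Schmidt norm. To prove this, factor out $e^{\pm i \lambda x^{*} \cdot \omega}$ and truncate the Taylor series of the remaining exponential before the order $\ell$. The tail is bounded by $\sum_{k \geq \ell} ( e R \vert \lambda \vert / k )^{k} \leq 2 e^{- \ell}$, and the polynomials of degree less than $\ell$ span a space of dimension at most $2 \ell^{n - 1}$ on $\Sp$.

For $i)$, apply \eqref{b5} to $E_{+}$ with $x^{*} = 0$ and $\ell = \lceil 8 \vert \lambda \vert \rceil$. Under \eqref{b1}, we have $\Vert T_{V} \Vert \leq C \vert \lambda \vert$. Thus $A_{V}$ has norm at most $e^{C \vert \lambda \vert}$ and is within $C$, in trace norm, of an operator of rank at most $C \vert \lambda \vert^{n - 1}$. Then \eqref{b4} gives $\ln \vert s_{V} ( \lambda ) \vert \leq C \vert \lambda \vert^{n}$.

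For $ii)$, note that $\im z / 3 \leq \arg z \leq \pi \im z$ when $z \in \CD$ and $\re z > 0$. So it suffices to prove
\begin{equation} \label{b6}
\ln \vert s_{V} ( \lambda ) \vert \leq C \eps \theta r^{n} , \qquad \lambda = r e^{i \theta} ,
\end{equation}
for $\theta \leq \eps$ small enough in terms of $n$ and $\eps$ only, and $r$ large. All the estimates will be uniform when $\theta$ stays away from $0$ and $V$ is replaced by $t V$, $t \in [ 1 , 2 ]$.

We begin by deforming the formula for $A_{V}$. Choose $f \in C_{0}^{\infty} ( ] 2 \eps , 1 - 2 \eps [ )$ with
\begin{equation*}
f \geq 0 , \qquad f' \leq 1 - \eps , \qquad f ( \rho ) \geq \rho - 4 \eps \quad \text{for } \rho \leq 1 - 3 \eps .
\end{equation*}
For instance, mollify $( 1 - \eps ) ( \rho - 3 \eps )_{+}$ and multiply by a non-increasing cut-off. Let $F ( x ) = f ( \vert x \vert ) x / \vert x \vert$. The matrix $d F$ is symmetric with eigenvalues $f' ( \rho )$ and $f ( \rho ) / \rho$, so that $d F \leq 1 - \eps$. For $\mu$ real and small, $\phi_{\mu} ( x ) = x + \mu F ( x )$ is a diffeomorphism with Jacobian $J_{\mu}$. The unitary operator $u \mapsto J_{\mu}^{1 / 2} u \circ \phi_{\mu}$ conjugates $P_{V}$ to
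\begin{equation*}
P_{\mu} = - \dive G_{\mu} \nabla + q_{\mu} + V_{\mu} , \qquad G_{\mu} = ( 1 + \mu \, d F )^{- 2} , \qquad q_{\mu} = J_{\mu}^{- 1 / 2} \dive \big( G_{\mu} \nabla J_{\mu}^{1 / 2} \big) ,
\end{equation*}
with $V_{\mu} = V \circ \phi_{\mu}$. The coefficients $G_{\mu}$, $q_{\mu}$ and $J_{\mu}^{1 / 2}$ are holomorphic for $\mu$ in a disc independent of $V$. By \eqref{a1}, $\mu \mapsto V_{\mu}$ extends to an entire function with values in $L^{\infty} ( K_{\eps} )$.

Let $\mu = - i \sigma$ with $0 \leq \sigma \leq \theta$. Then $G_{\mu} = 1 + 2 i \sigma \, d F + \CO ( \theta^{2} )$, with a remainder independent of $V$. For $\theta$ small in terms of $n$ and $\eps$, and all $\xi \in \C^{n}$, we deduce
\begin{equation*}
- \im \big( e^{- i ( 2 - \eps ) \theta} G_{\mu} \xi \cdot \overline{\xi} \big) \geq \frac{\eps \theta}{2} \vert \xi \vert^{2} , \qquad \im \big( e^{- i ( 2 - \eps ) \theta} \lambda^{2} \big) \geq \frac{\eps \theta}{2} r^{2} .
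\end{equation*}
As $q_{\mu} + V_{\mu}$ is bounded, it follows that
\begin{equation*}
- \im \big( e^{- i ( 2 - \eps ) \theta} \langle ( P_{\mu} - \lambda^{2} ) u , u \rangle \big) \geq \frac{\eps \theta}{2} \Vert \nabla u \Vert_{L^{2}}^{2} + \Vert u \Vert_{L^{2}}^{2} ,
\end{equation*}
for $r$ large and $u \in H^{1} ( \R^{n} )$. By the Lax--Milgram theorem, $P_{\mu} - \lambda^{2} : H^{1} \to H^{- 1}$ is invertible for $\mu$ in the segment $[ 0 , - i \theta ]$, and its inverse has norm at most $1$ on $L^{2}$. Consequently, the function
\begin{equation*}
\mu \longmapsto \nu ( \lambda ) \int_{K_{\eps}} e^{- i \lambda \phi_{\mu} \cdot \omega} \, T_{\mu} \big( e^{i \lambda \phi_{\mu} \cdot \omega'} \big) \, d x , \qquad T_{\mu} = J_{\mu}^{1 / 2} \big( V_{\mu} - V_{\mu} ( P_{\mu} - \lambda^{2} )^{- 1} V_{\mu} \big) J_{\mu}^{1 / 2} ,
\end{equation*}
is holomorphic near this segment. Since $T_{V} = V - V ( P_{V} - \lambda^{2} )^{- 1} V$, a change of variables shows that it equals the kernel of $A_{V} ( \lambda )$ for real $\mu$. It is therefore constant. Taking $\mu = - i \theta$, we obtain
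\begin{equation} \label{b7}
A_{V} ( \lambda ) = \nu ( \lambda ) \, {}^{t} \widetilde{E}_{-} T \widetilde{E}_{+} , \qquad \Vert T \Vert = \CO ( 1 ) ,
\end{equation}
where $\widetilde{E}_{\pm} : L^{2} ( \Sp ) \to L^{2} ( K_{\eps} )$ has kernel $e^{\pm i \lambda \zeta ( x ) \cdot \omega}$ with $\zeta ( x ) = x - i \theta F ( x )$.

We now estimate \eqref{b7}. Split $\widetilde{E}_{\pm} = E_{\pm}^{\rm b} + E_{\pm}^{\rm e}$ according to the partition of $K_{\eps}$ into its bulk $\vert x \vert \leq 1 - 3 \eps$ and its edge $\vert x \vert > 1 - 3 \eps$. With $\rho = \vert x \vert$,
\begin{equation*}
\vert \im ( \lambda \zeta ( x ) ) \vert = r \big( \rho \sin \theta - f ( \rho ) \theta \cos \theta \big) .
\end{equation*}
This is at most $\theta r$ everywhere, and at most $5 \eps \theta r$ in the bulk. Hence the Hilbert--Schmidt norms of $E_{\pm}^{\rm e}$ and $E_{\pm}^{\rm b}$ are bounded by $C e^{\theta r}$ and $C e^{5 \eps \theta r}$ respectively.

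The edge lies within $C \eps$ of the two $( n - 2 )$-dimensional spheres $\Sp \cap \{ x_{j} = 0 \}$, $j = 1 , 2$. It can thus be cut into at most $C \eps^{2 - n}$ pieces of diameter at most $\eps$. On each piece, we apply \eqref{b5} with $R = 2 \eps$ and $\ell = \lceil 16 \eps r \rceil$. This approximates $E_{\pm}^{\rm e}$ by an operator of rank at most $C \eps r^{n - 1}$, with an error $\CO ( e^{- 15 \eps r} )$. In the bulk, we take $x^{*} = 0$, $R = 2$ and $\ell = \lceil 16 r \rceil$, which gives a rank at most $C r^{n - 1}$ and an error $\CO ( e^{- 15 r} )$. Since $\theta \leq \eps$, the resulting errors in \eqref{b7} tend to $0$ in trace norm. By \eqref{b4},
\begin{align*}
\Lambda \big( \nu \, {}^{t} \widetilde{E}_{-} T E_{+}^{\rm e} \big) + \Lambda \big( \nu \, {}^{t} E_{-}^{\rm e} T E_{+}^{\rm b} \big) & \leq C \eps r^{n - 1} \big( 2 \theta r + \CO ( \ln r ) \big) , \\
\Lambda \big( \nu \, {}^{t} E_{-}^{\rm b} T E_{+}^{\rm b} \big) & \leq C r^{n - 1} \big( 10 \eps \theta r + \CO ( \ln r ) \big) .
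\end{align*}
The sum of these three operators is $A_{V} ( \lambda )$, and \eqref{b6} follows.
\end{proof}

For the perturbation \eqref{a7}, the factor $\eps$ is absent.

\begin{lemma}\sl \label{l4}
Let $0 < \theta \leq 1 / 4$. For $r$ large, $W = W_{r , \theta}$ and $\lambda$ as in Lemma \ref{l1}, we have
\begin{equation*}
\ln \vert s_{W} ( \lambda ) \vert \geq c_{1} \theta r^{n} .
\end{equation*}
\end{lemma}

\begin{proof}
Let $p^{*} = ( x^{0} + y^{0} ) / 2$. Conjugating $A_{W}$ by the function $e^{i \lambda p^{*} \cdot \omega}$ leaves the determinant unchanged. So we may replace $x$ by $x - p^{*}$ in the kernels of $E_{\pm}$. Note that $\vert p_{j} - p^{*} \vert \leq L / 2 + a$ and that $\vert x - p^{*} \vert \leq L / 2 + 2 a$ on $\supp W$. Define $\CE_{\pm} : L^{2} ( \Sp ) \to \C^{2 m}$ by the kernels $e^{\pm i \lambda ( p_{j} - p^{*} ) \cdot \omega}$, and set
\begin{equation*}
\eta = \nu ( \lambda ) e^{- 3 L \tau / 4} , \qquad \CB = \eta \, {}^{t} \CE_{-} \CE_{+} .
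\end{equation*}

We have $\CE_{+} {}^{t} \CE_{-} = \CQ$. By Lemma \ref{l1} and $L / 4 - 31 a > L / 5$, all the singular values of $1 + \eta \CQ$ exceed $e^{L \tau / 5}$ for $r$ large, and $\Vert \eta ( 1 + \eta \CQ )^{- 1} \Vert \leq 2 \Vert \CQ^{- 1} \Vert$. It follows that
\begin{gather}
\vert \det ( 1 + \CB ) \vert = \vert \det ( 1 + \eta \CQ ) \vert \geq e^{2 m L \tau / 5} , \label{b8} \\
\Vert ( 1 + \CB )^{- 1} \Vert = \big\Vert 1 - {}^{t} \CE_{-} \, \eta ( 1 + \eta \CQ )^{- 1} \CE_{+} \big\Vert \leq r^{C} e^{33 a \tau} . \label{b9}
\end{gather}

Write $A_{W} = \CB + \CR_{1} + \CR_{2}$ with $\CR_{1} = \nu \, {}^{t} E_{-} ( T_{W} - W ) E_{+}$. The operator $T_{W} - W = - W R_{0} T_{W}$ is localized in $\supp W$ on both sides, and its norm is at most $C \Vert W \Vert^{2} \leq r^{C} e^{- 3 L \tau / 2}$. Hence
\begin{equation*}
\Vert \CR_{1} \Vert_{\tr} \leq r^{C} e^{- ( L / 2 - 4 a ) \tau} .
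\end{equation*}
The kernel of $\CR_{2}$ is
\begin{equation*}
\eta \sum_{j} e^{- i \lambda ( p_{j} - p^{*} ) \cdot ( \omega - \omega' )} \big( \widehat{w} ( \lambda ( \omega - \omega' ) ) - 1 \big) .
\end{equation*}
Here $\vert \lambda ( \omega - \omega' ) \vert \leq 3 r$ and $\tau \leq r / 4$. By \eqref{a6} and the Cauchy inequalities, this kernel is $\CO ( e^{- r / 2} )$ in each space $C^{k} ( \Sp \times \Sp )$. Thus $\Vert \CR_{2} \Vert_{\tr} = \CO ( e^{- 2 \tau} )$.

As $37 a < L / 2$, \eqref{b9} shows that $( 1 + \CB )^{- 1} ( \CR_{1} + \CR_{2} )$ tends to $0$ in trace norm. Therefore $s_{W} ( \lambda ) = ( 1 + o ( 1 ) ) \det ( 1 + \CB )$. We conclude with \eqref{b8}, since $m \tau \geq c \theta r^{n}$.
\end{proof}

The last lemma allows us to add potentials. On average over real coupling constants, the determinant of a sum is essentially at least as large as that of each term.

\begin{lemma}\sl \label{l5}
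Fix an integer $d \geq 0$, $0 < \delta \leq 1$ and $M > 0$. Let $V_{0} , \ldots , V_{d} \in \CV_{\eps}$, possibly depending on $r$, satisfy $\Vert V_{j} \Vert \leq M$. Set $V ( t ) = \sum_{j} t_{j} V_{j}$ and let $\overline{u}_{r}$ be the mean of $u_{V ( t ) , r}$ over $t \in [ 1 , 1 + \delta ]^{d + 1}$. Then, uniformly in $\CD$ as $r \to + \infty$,
\begin{equation*}
\max ( 0 , u_{V_{0} , r} , \ldots , u_{V_{d} , r} ) - \CO \Big( \frac{1}{\ln r} \Big) \leq \overline{u}_{r} \leq C_{1} .
\end{equation*}
\end{lemma}

\begin{proof}
Let first $\Phi$ be a holomorphic function of one variable near $\vert t \vert \leq R$, with $\vert \Phi \vert \leq 1$ on this disc. We claim that, for $R$ large and $\vert t^{*} \vert \leq 2$,
\begin{equation} \label{b10}
\frac{1}{\delta} \int_{1}^{1 + \delta} g ( t ) \, d t \leq \Big( 1 + \frac{M_{\delta}}{\ln R} \Big) g ( t^{*} ) , \qquad g = - \ln \vert \Phi \vert ,
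\end{equation}
where $M_{\delta}$ depends only on $\delta$. We may assume $\Phi \not\equiv 0$. Then $g$ is the sum of a non-negative harmonic function and of the Green functions
\begin{equation*}
g_{b} ( t ) = \ln R - \ln \vert t - b \vert + \ln \vert 1 - \overline{b} t / R^{2} \vert ,
\end{equation*}
where $b$ runs over the zeros of $\Phi$ in the open disc. It is enough to check \eqref{b10} for each term. For the harmonic term, and for $g_{b}$ with $\vert b \vert \geq \sqrt{R}$, it follows from Harnack's inequality in $\vert t \vert < \sqrt{R}$. If $\vert b \vert < \sqrt{R}$, then
\begin{equation*}
g_{b} ( t^{*} ) \geq \ln R - \ln ( 2 + \vert b \vert ) - 1 \geq \frac{1}{3} \ln R ,
\end{equation*}
whereas the mean of $g_{b}$ on $[ 1 , 1 + \delta ]$ exceeds $\ln R - \ln ( 2 + \vert b \vert )$ by at most a constant depending on $\delta$. This proves \eqref{b10}.

Now let $z \in \CD$ and $R = \sqrt{r}$. For $r$ large, $2 r_{V ( t )} < r$ on the polydisc $\vert t_{j} \vert \leq R$. By Lemma \ref{l3} $i)$, the holomorphic function $\Phi ( t ) = e^{- C_{1} r^{n}} s_{V ( t )} ( r z )$ is bounded by $1$ there. Applying \eqref{b10} to each variable in turn gives
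\begin{equation*}
0 \leq C_{1} - \overline{u}_{r} ( z ) \leq \Big( 1 + \frac{M_{\delta}}{\ln R} \Big)^{d + 1} \big( C_{1} - u_{V ( t^{*} ) , r} ( z ) \big) ,
\end{equation*}
when $t^{*}$ is $0$ or a vector of the canonical basis. Among these points, choose one which maximizes $u_{V ( t^{*} ) , r} ( z )$. The maximum is non-negative because $s_{0} = 1$. Hence the last factor is at most $C_{1}$, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t1}]
We assume $4 C_{2} \eps \leq c_{1}$ and set $\theta_{0} = \min ( \eps , \theta_{\eps} / 3 )$. Fix once and for all three smooth functions $\alpha_{1} , \alpha_{2} , \beta$ with values in $[ 0 , 1 ]$ as follows. The function $\alpha_{1}$ is supported in $] 1 , 2 [$ and equals $1$ on $[ 5 / 4 , 7 / 4 ]$. The function $\alpha_{2}$ is supported in $] 3 / 4 , 9 / 4 [$ and equals $1$ on $[ 1 , 2 ]$. The function $\beta$ is supported in $] - 1 , 3 [$, is convex on $[ 0 , + \infty [$ and satisfies $\beta , \beta'' \geq c_{2}$ on $[ 0 , 2 ]$. For $0 < \theta \leq \theta_{0}$ and $z = x + i y$, let
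\begin{equation} \label{b11}
Z_{j} ( V , r , \theta ) = \frac{1}{2 \pi} \int_{\CD} u_{V , r} ( z ) \Big( \theta^{- 2} \alpha_{j} ( x ) \beta'' ( y / \theta ) + \alpha_{j}'' ( x ) \beta ( y / \theta ) \Big) .
\end{equation}
Lemma \ref{l2} $ii)$ with $\varphi = \alpha_{j} ( x ) \beta ( y / \theta )$ gives, for each $V \in \CV_{\eps}$,
\begin{equation} \label{b12}
Z_{1} ( V , r , \theta ) \leq \frac{N_{V} ( r , 3 \theta )}{r^{n}} + o ( 1 ) , \qquad Z_{2} ( V , r , \theta ) \geq c_{2} \frac{N_{V} ( r , \theta )}{r^{n}} - o ( 1 ) .
\end{equation}

Let $V$ be radially analytic, $\CN$ a neighborhood of $V$ in $\CV_{\eps}$ and $0 < \theta \leq \theta_{0}$. We claim that, for all $r$ large, there are $V^{1} , V^{2} , V^{3} \in \CN$ such that
\begin{equation} \label{b13}
I ( V^{1} , r ) \geq I ( V , r ) + \frac{c_{1} \theta^{2}}{300} , \qquad Z_{1} ( V^{2} , r , \theta ) > c_{3} , \qquad Z_{2} ( V^{3} , r , \theta ) < C_{3} \eps .
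\end{equation}

Take $4 \theta$-separated points $\rho_{1} , \ldots , \rho_{d} \in [ 4 / 3 , 5 / 3 ]$ with $d \geq 1 / ( 12 \theta )$. We apply Lemma \ref{l5} with $V_{0} = V$ and $V_{j} = W_{\rho_{j} r , \theta}$ for $j \geq 1$. By \eqref{a8}, we can fix $\delta$ so that $V ( t ) \in \CN$ for all $t \in [ 1 , 1 + \delta ]^{d + 1}$ and $r$ large. Let $\lambda_{j}$ be the point associated with $V_{j}$ by Lemma \ref{l1}, and let $D_{j}$ be the open disc of center $\lambda_{j} / r$ and radius $\theta / 4$. Since $D_{j} \subset \{ \vert z - \rho_{j} \vert < 2 \theta \}$, these discs are disjoint. Their union $\Omega$ satisfies
\begin{equation*}
\Omega \subset [ 5 / 4 , 7 / 4 ] + i [ \theta / 4 , 2 \theta ] , \qquad \vert \Omega \vert \geq \theta / 100 .
\end{equation*}
By Lemma \ref{l4} and subharmonicity, the mean of $u_{V_{j} , r}$ on $D_{j}$ is at least $c_{1} \theta$. Lemma \ref{l5} then implies
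\begin{equation} \label{b14}
\int_{\Omega} \overline{u}_{r} \geq c_{1} \theta \vert \Omega \vert - o ( 1 ) .
\end{equation}
On $\Omega$, we have $u_{V , r} \leq 2 C_{2} \eps \theta \leq c_{1} \theta / 2$ by Lemma \ref{l3} $ii)$. On $\CD \setminus \Omega$, we have $\overline{u}_{r} \geq u_{V , r} - o ( 1 )$ by Lemma \ref{l5}. Consequently,
\begin{equation*}
\int_{\CD} \overline{u}_{r} \geq I ( V , r ) + \frac{c_{1} \theta^{2}}{200} - o ( 1 ) .
\end{equation*}
The left-hand side is the mean of $I ( V ( t ) , r )$, so some $V^{1} = V ( t )$ is suitable.

The mean of $Z_{1} ( V ( t ) , r , \theta )$ is given by \eqref{b11} with $\overline{u}_{r}$ in place of $u_{V , r}$. Recall that $- o ( 1 ) \leq \overline{u}_{r} \leq C_{1}$. The term containing $\alpha_{1}''$ is thus bounded by $C \theta$. The weight of the other term is non-negative, and at least $c_{2} \theta^{- 2}$ on $\Omega$. By \eqref{b14}, the mean is at least $c_{1} c_{2} / ( 200 \pi ) - C \theta - o ( 1 )$. Since $\theta \leq \eps$ and $\eps$ is small, this gives $V^{2}$.

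Finally, apply Lemma \ref{l5} with $d = 0$ and $V_{0} = V$. The new function $\overline{u}_{r}$ still satisfies $- o ( 1 ) \leq \overline{u}_{r} \leq C_{1}$. By Lemma \ref{l3} $ii)$, we also have $\limsup_{r} \overline{u}_{r} ( z ) \leq 3 C_{2} \eps \theta$ when $\re z > 0$ and $0 < \im z \leq 3 \theta$. By Fatou's lemma, the mean of $Z_{2} ( t_{0} V , r , \theta )$ is at most $C \eps + C \theta + o ( 1 )$. This gives $V^{3}$ and proves \eqref{b13}.

Set $\gamma_{0} = c_{1} \theta_{0}^{2} / 900$. For integers $k , \ell \geq 1$, consider the subsets of $\CV_{\eps}$
\begin{align*}
\CU^{1}_{k} & = \big\{ V ; \ I ( V , r' ) > I ( V , r ) + \gamma_{0} \text{ for some } r , r' > \max ( k , 2 r_{V} ) \big\} , \\
\CU^{2}_{k , \ell} & = \big\{ V ; \ Z_{1} ( V , r , \theta_{0} / \ell ) > c_{3} \text{ for some } r > \max ( k , 2 r_{V} ) \big\} , \\
\CU^{3}_{k} & = \big\{ V ; \ Z_{2} ( V , r , \theta_{0} ) < C_{3} \eps \text{ for some } r > \max ( k , 2 r_{V} ) \big\} .
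\end{align*}
They are open, by the continuity of $V \mapsto u_{V , r} \in L^{1} ( \CD )$. The last two are dense, by \eqref{b13} and the density of the radially analytic potentials.

To see that $\CU^{1}_{k}$ is dense, let $V$ be radially analytic and $\CN$ a neighborhood of $V$. The number $I_{-} = \liminf_{r} I ( V , r )$ is finite by Lemmas \ref{l2} $i)$ and \ref{l3} $i)$. Fix $r > \max ( k , 2 r_{V} )$ with $I ( V , r ) < I_{-} + \gamma_{0}$. After shrinking $\CN$, these two inequalities hold for all the elements of $\CN$. For $r'$ large, we have $I ( V , r' ) > I_{-} - \gamma_{0}$, and \eqref{b13} with $\theta = \theta_{0}$ provides $V^{1} \in \CN$ such that
\begin{equation*}
I ( V^{1} , r' ) \geq I ( V , r' ) + 3 \gamma_{0} > I_{-} + 2 \gamma_{0} > I ( V^{1} , r ) + \gamma_{0} .
\end{equation*}
Hence $V^{1} \in \CU^{1}_{k}$.

By Baire's theorem, the intersection of all these sets is a dense $G_{\delta}$ subset of $\CV_{\eps}$. Its elements satisfy $\limsup_{r} I ( V , r ) \geq \liminf_{r} I ( V , r ) + \gamma_{0}$. Lemma \ref{l2} $i)$ then gives assertion $i)$ with $\gamma = \gamma_{0} / c_{0}$. Assertion $ii)$ follows from \eqref{b12}, because $N_{V} ( r , \theta )$ is non-decreasing in $\theta$.

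It remains to treat $\{ V \in \CV_{\eps} ; \ V \geq 0 \}$, which is a complete metric space. Its radially analytic elements which are positive on $K'$ are dense in it: add a small non-negative function positive on $K'$, and then use \eqref{a2}. For such a $V$, \eqref{a8} shows that all the potentials $V ( t )$ above are non-negative when $r$ is large. The same proof therefore applies.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Ag}
S.~Agmon, \emph{Spectral properties of Schr\"odinger operators and scattering theory}, Ann. Scuola Norm. Sup. Pisa Cl. Sci. (4) \textbf{2} (1975), 151--218.

\bibitem{BFRZ}
J.-F. Bony, S.~Fujii\'e, T.~Ramond, and M.~Zerzeri, \emph{An example of resonance instability}, arXiv preprint (2020).

\bibitem{Ch05}
T.~Christiansen, \emph{Several complex variables and the distribution of resonances in potential scattering}, Comm. Math. Phys. \textbf{259} (2005), 711--728.

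\bibitem{Ch06}
T.~Christiansen, \emph{Schr\"odinger operators with complex-valued potentials and no resonances}, Duke Math. J. \textbf{133} (2006), 313--323.

\bibitem{Ch12}
T.~Christiansen, \emph{Schr\"odinger operators and the distribution of resonances in sectors}, Anal. PDE \textbf{5} (2012), 961--982.

\bibitem{ChHi05}
T.~Christiansen and P.~Hislop, \emph{The resonance counting function for Schr\"odinger operators with generic potentials}, Math. Res. Lett. \textbf{12} (2005), 821--826.

\bibitem{ChHi10}
T.~Christiansen and P.~Hislop, \emph{Maximal order of growth for the resonance counting functions for generic potentials in even dimensions}, Indiana Univ. Math. J. \textbf{59} (2010), 621--660.

\bibitem{ChHi16}
T.~Christiansen and P.~Hislop, \emph{Some remarks on resonances in even-dimensional Euclidean scattering}, Trans. Amer. Math. Soc. \textbf{368} (2016), 1361--1385.

\bibitem{Cu}
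T.~Cunningham, \emph{Schr\"odinger operators with generic potentials achieve maximal resonance density}, arXiv:2606.09358 (2026).

\bibitem{DaPu}
E.~B. Davies and A.~Pushnitski, \emph{Non-Weyl resonance asymptotics for quantum graphs}, Anal. PDE \textbf{4} (2011), 729--756.

\bibitem{DiNg}
T.-C. Dinh and V.-A. Nguy\^en, \emph{Distribution of scattering resonances for generic Schr\"odinger operators}, J. Funct. Anal. \textbf{278} (2020).

\bibitem{DiVu}
T.-C. Dinh and D.-V. Vu, \emph{Asymptotic number of scattering resonances for generic Schr\"odinger operators}, Comm. Math. Phys. \textbf{326} (2014), 185--208.

\bibitem{DyZw}
S.~Dyatlov and M.~Zworski, \emph{Mathematical theory of scattering resonances}, Graduate Studies in Mathematics, vol. 200, American Mathematical Society, 2019.

\bibitem{Fr}
R.~Froese, \emph{Asymptotic distribution of resonances in one dimension}, J. Differential Equations \textbf{137} (1997), 251--272.

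\bibitem{GoTy}
S.~Goreinov and E.~Tyrtyshnikov, \emph{The maximal-volume concept in approximation by low-rank matrices}, Contemp. Math. \textbf{280} (2001), 47--51.

\bibitem{HaSj}
M.~Hager and J.~Sj\"ostrand, \emph{Eigenvalue asymptotics for randomly perturbed non-selfadjoint operators}, Math. Ann. \textbf{342} (2008), 177--243.

\bibitem{Hu}
W.~Hunziker, \emph{Distortion analyticity and molecular resonance curves}, Ann. Inst. H. Poincar\'e Phys. Th\'eor. \textbf{45} (1986), 339--358.

\bibitem{LiLo}
J.~Lipovsk\'y and V.~Lotoreichik, \emph{Asymptotics of resonances induced by point interactions}, arXiv:1708.03509 (2017).

\bibitem{MeSj}
A.~Melin and J.~Sj\"ostrand, \emph{Determinants of pseudodifferential operators and complex deformations of phase space}, Methods Appl. Anal. \textbf{9} (2002), 177--237.

\bibitem{SeSi}
E.~Seiler and B.~Simon, \emph{An inequality among determinants}, Proc. Nat. Acad. Sci. U.S.A. \textbf{72} (1975), 3277--3278.

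\bibitem{Sj}
J.~Sj\"ostrand, \emph{Weyl law for semi-classical resonances with randomly perturbed potentials}, M\'em. Soc. Math. France (2014), no.~136.

\bibitem{St}
P.~Stefanov, \emph{Sharp upper bounds on the number of the scattering poles}, J. Funct. Anal. \textbf{231} (2006), 111--142.

\bibitem{Vo1}
G.~Vodev, \emph{Sharp bounds on the number of scattering poles in even-dimensional spaces}, Duke Math. J. \textbf{74} (1994), 1--17.

\bibitem{Vo2}
G.~Vodev, \emph{Sharp bounds on the number of scattering poles in the two-dimensional case}, Math. Nachr. \textbf{170} (1994), 287--297.

\bibitem{Zw87}
M.~Zworski, \emph{Distribution of poles for scattering on the real line}, J. Funct. Anal. \textbf{73} (1987), 277--296.

\bibitem{Zw89a}
M.~Zworski, \emph{Sharp polynomial bounds on the number of scattering poles of radial potentials}, J. Funct. Anal. \textbf{82} (1989), 370--403.

\bibitem{Zw89b}
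M.~Zworski, \emph{Sharp polynomial bounds on the number of scattering poles}, Duke Math. J. \textbf{59} (1989), 311--323.

\bibitem{Zw17}
M.~Zworski, \emph{Mathematical study of scattering resonances}, Bull. Math. Sci. \textbf{7} (2017), 1--85.

\end{thebibliography}

\end{document}
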